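\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{condition}[equation]{Condition}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\Mod}{\mathrm{Mod}\text{-}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fs}{\mathfrak s}
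\newcommand{\bb}{\mathbf b}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\wh}{\widehat}

\title{Bernstein blocks and the local Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a local Langlands correspondence for supercuspidal representations, if it has the standard properties, determines every Bernstein block of every connected reductive $p$-adic group as a category. The block is equivalent to the category of all modules over an algebra that we write down from the enhanced $L$-parameter of its cuspidal support. The main step is to show that a correspondence which is functorial for isogenies automatically preserves the $2$-cocycles of Clifford theory, for character twists and Weyl group elements simultaneously. The same step gives the bijection in Kaletha's conjecture for a large class of disconnected groups.
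\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$ and let $H$ be a connected reductive group over $F$. Every Bernstein block $\Rep^{\fs}(H(F))$ is the module category of an algebra, and Aubert, Moussaoui and Solleveld \cite{AMS1,AMS2} proposed that this algebra can be recovered from the enhanced $L$-parameter of the cuspidal support. Roughly, the algebra depends on a complex torus with an action of a finite group, on Hecke parameters, and on a $2$-cocycle. The usual desiderata for the local Langlands correspondence predict the first two. The cocycle looks different, since it comes from composing intertwining operators, whereas the correspondence is only a map of sets. Abe and Ohara \cite{AO} recently conjectured its value for supercuspidal blocks, and confirmed their conjecture for non-singular representations. In this paper we show that the desiderata do determine the cocycle, for every block, and we deduce a description of the whole category.

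To state the result, suppose first that $H=G_b$ is the inner form of a quasi-split group $G$ defined by a basic isocrystal $b$. Write $\fs=[M_b,\pi]$ with $\pi$ unitary supercuspidal, and let $(\varphi,\rho)$ be the enhanced parameter of $\pi$. Thus $\rho$ is a representation of the centralizer $S_\varphi$ of $\varphi$ in $\wh M$. The torus $X=Z(\wh M)^{\Gamma_F,\circ}$ acts on parameters by unramified twists. Let $N$ be the group of elements of $\wh G$ that normalize ${}^LM$ and carry $(\varphi,\rho)$ to one of its twists by $X$. The finite group $\Omega=N/S_\varphi$ acts on $X$, and the obstruction to extending $\rho$ to $N$ is a central extension $E^\vee$ of $\Omega$ by $\C^\times$. Inside the crossed product of $\C(X)$ with $E^\vee$ we cut out an algebra $\cH^{\fs^\vee}$ by residue conditions along the zeros and poles of the adjoint $L$-factors of $\varphi$. A general $H$ is treated through an embedding into some $G_b$.

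\begin{theorem}[Theorems \ref{thm:main} and \ref{thm:all}]\label{intro1}
Suppose given a local Langlands correspondence for supercuspidal representations that is functorial for isogenies (Assumption \ref{A1}) and satisfies Langlands' formula for the Plancherel measure (Assumption \ref{A2}). Then for every connected reductive group $H$ over $F$ and every inertial class $\fs$ of $H$, there is an equivalence
\[
\Rep^{\fs}(H(F))\simeq\Mod\cH^{\fs^\vee},
\]
linear over the Bernstein center.
\end{theorem}

There is no condition on $p$, on ramification, on the inner form, or on the length of the representations. The proof has two parts. The first is unconditional: the block is described by the same residue construction, applied to the obstruction to extending $\pi$ to the normalizer of $M_b$, with unramified twists allowed (Theorem \ref{thm:block}). The second compares the two obstructions.

\begin{theorem}[Theorem \ref{thm:comparison}]\label{intro2}
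Under Assumption \ref{A1}, let $A$ be a finite group of pinned automorphisms of $G$. Suppose that the stabilizer of each $F$-simple factor of $G_{\ad}$ acts on that factor through a group with cyclic Sylow subgroups. Then a supercuspidal representation of $G_b(F)$ and its enhanced parameter define isomorphic central extensions of their common stabilizer in $Z^1(W_F,Z(\wh G)^\circ)\rtimes A$.
\end{theorem}

The condition on $A$ holds for the Weyl group of any Levi subgroup (Lemma \ref{lem:weyl}). It also holds for every $A$ when the simple factors of $G_{\ad}$ are absolutely simple. Theorem \ref{intro2} therefore yields the bijection in Kaletha's conjecture \cite{Kal22} for these disconnected groups $G\rtimes A$ (Corollary \ref{cor:disc}).

Here is how a map of sets can detect a cocycle. If $\pi\otimes\chi\simeq\pi$, there is a central extension of $G$ by a torus on which $\chi$ becomes trivial. The eigenspaces of an intertwiner become separate representations of that group, so its correspondence singles out a matching intertwiner on the spectral side. This matching is multiplicative on commuting pairs. In a product of groups, several non-commuting pairs combine into a commuting one, and this forces multiplicativity in general. Automorphisms are then handled by a reduction to tori and to simple groups, where the Schur multiplier vanishes.

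Like the conjecture of \cite{AO}, Theorems \ref{intro1} and \ref{intro2} presuppose a correspondence. We do not construct one, and we do not verify Assumption \ref{A1} for the existing explicit constructions, which depend on choices. Nor do we compare $\cH^{\fs^\vee}$ with the presentation in \cite{AMS2}, or prove character identities for disconnected groups.

\subsection*{Relation to prior work}

For $M=G$, the class of $E^\vee$ is the pullback to $\Omega$ of the class defined in \cite{AO}, and Theorem \ref{intro2} with $A=1$ contains the isocrystal form of their conjecture. Our concern is with the remaining blocks, where the Weyl group enters.

Building on Heiermann \cite{Hei}, Solleveld \cite{Sol22} showed that the algebra of any block is generically a twisted crossed product, and described its modules of finite length. He left the cocycle unidentified and asked how it is related to the inner form. Its agreement with the spectral cocycle at each point of the torus is needed for \cite[Conjecture 2]{AMS1}, and is a hypothesis in \cite{AX}. Chao and Li \cite{CL} studied the cocycle for inner forms of $\mathrm{SL}_n$, using \cite{HS}. Solleveld and Xu \cite{SX} obtained an equivalence for non-singular depth-zero representations of finite length. For large $p$, Mishra \cite{Mis} constructs a correspondence and matches the cocycles on point stabilizers, which gives a bijection on irreducible representations. Theorem \ref{intro1} requires the class on all of $\Omega$, which these restrictions do not determine. The disconnected conjecture is proved for tori in \cite{Kal22}, and essentially unipotent supercuspidal representations are treated in \cite{Fuj}.

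Several of our tools are borrowed. The residue construction is modeled on \cite{GKV}, and the duality for tori on \cite[Appendix A]{KS} and \cite{Kot97}. The reduction to simple groups resembles the one used for the McKay conjecture \cite{IMN}, and the passage to products resembles the Mermin--Peres square \cite{Mer}.

\subsection*{Structure of the paper}

Section \ref{sec:notation} states the assumptions. Section \ref{sec:ext} defines the two central extensions, and Section \ref{sec:comp} proves Theorem \ref{intro2}. Section \ref{sec:block} computes the algebra of a block. Section \ref{sec:spec} proves Theorem \ref{intro1}. Appendix \ref{app} contains the facts about Weyl groups that we use.

\section{Notation and assumptions}\label{sec:notation}

We write $\Gamma_F$ and $W_F$ for the Galois and Weil groups, $\breve F$ for the completed maximal unramified extension, and $\Fr$ for the arithmetic Frobenius. Class field theory is normalized so that uniformizers correspond to $\Fr$. One may equally use the geometric Frobenius, as \cite{AO} does, provided it is also used to define $G_b$ below.

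A \emph{pinned group} is a quasi-split connected reductive $F$-group with an $F$-pinning. A \emph{morphism} $f\colon G_1\to G$ of pinned groups is a homomorphism with central kernel, whose image contains $G_{\der}$, and which induces an isomorphism of pinned adjoint groups. It has duals $\wh f$ and ${}^Lf$. We put $G_{\ab}=G/G_{\der}$, and we identify its dual $\wh G_{\ab}$ with $Z(\wh G)^\circ$.

A basic element $b\in G(\breve F)$ defines an inner form with $G_b(F)=\{g\in G(\breve F)\mid gb\Fr(g)^{-1}=b\}$. The Kottwitz map $\kappa$ is a bijection from the basic $\Fr$-conjugacy classes to $X^*(Z(\wh G)^{\Gamma_F})=\pi_1(G)_{\Gamma_F}$ \cite{Kot85}. Let $\Irr_{\cusp}(G)$ be the set of isomorphism classes of pairs $(b,\pi)$, with $\pi$ an irreducible supercuspidal representation of $G_b(F)$. Let $\Phi_e(G)$ be the set of $\wh G$-classes of pairs $(\varphi,\rho)$, where $\varphi\colon W_F\times\mathrm{SL}_2(\C)\to{}^LG$ is an $L$-parameter and $\rho$ is an irreducible algebraic representation of its centralizer $S_\varphi$ in $\wh G$.

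\begin{assumption}\label{A1}
For each pinned group $G$ we are given an injection $\Irr_{\cusp}(G)\to\Phi_e(G)$, written $(b,\pi)\mapsto(\varphi,\rho)$, with the following properties.
\begin{enumerate}
\item The group $Z(\wh G)^{\Gamma_F}$ acts on $\rho$ through $\kappa(b)$.
\item The maps are compatible with direct products, and with twisting by characters of $G_{\ab}(F)$.
\item If $f\colon G_1\to G$ is a morphism, $(b_1,\pi_1)\mapsto(\varphi_1,\rho_1)$ and $(b,\pi)\mapsto(\varphi,\rho)$, then
\[
\dim\Hom_{G_{1,b_1}(F)}(\pi_1,\pi\circ f)=\dim\Hom_{S_\varphi}(\rho_1\circ\wh f,\rho).
\]
The two sides are computed after arranging $b=f(b_1)$ and $\varphi_1={}^Lf\circ\varphi$, respectively, and each is zero if this is impossible.
\item For $G=\Res_{F'/F}\GL_n$, the image contains every pair whose parameter is an irreducible representation of $W_{F'}$.
\end{enumerate}
\end{assumption}

These properties are expected of the correspondence normalized by the pinning and a fixed additive character. Property (3) is the refined form of \cite[10.3(5)]{Bor}; see \cite[Conjecture 1]{AP}, \cite[Conjecture 2]{Sol20} and \cite[Conjecture 6.15]{Tai}.

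Let $P$ be a standard parabolic subgroup of $G$, with standard Levi factor $M$. Let $\Sigma$ be the set of reduced roots of the split center $A_M$, those in $P$ being positive. Let $W$ be the group of $\Gamma_F$-fixed elements of the absolute Weyl group that preserve the set of simple roots of $M$. It acts on $M$ by pinned automorphisms (Appendix \ref{app}), and it acts faithfully on $X=Z(\wh M)^{\Gamma_F,\circ}$. We regard $y\in X$ as the unramified cocycle sending $\Fr$ to $y$, and write $\chi_y$ for the associated character. Let $X_u$ be the maximal compact subgroup of $X$.

After replacing $b$ within its class, any Levi subgroup of $G_b$ takes the form $M_b$ with $b\in M(\breve F)$. For a supercuspidal representation $\pi$ of $M_b(F)$ and $\alpha\in\Sigma$, let $j_\alpha(y)$ be the scalar obtained by composing the two standard rank-one intertwining operators for $\pi\otimes\chi_y$. It is the inverse of the Plancherel factor. Let $\wh{\mathfrak n}_\alpha$ be the sum of the root spaces of $\wh G$ for the $a^\vee$ such that $a|_{A_M}$ is a positive multiple of $\alpha$, and put
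\[
r^\vee_\alpha(y)=L(0,\wh{\mathfrak n}_\alpha\circ y\varphi)\big/L(1,\wh{\mathfrak n}_\alpha\circ y\varphi).
\]
The next assumption is Langlands' conjecture \cite[Appendix II]{Lan76}, up to constants. It is used only in Section \ref{sec:spec}.

\begin{assumption}\label{A2}
If $\pi$ is unitary, then $\varphi$ is bounded and $j_\alpha$ is a positive constant times $r^\vee_\alpha r^\vee_{-\alpha}$.
\end{assumption}

We use the following form of Clifford theory \cite[\S2]{Tad}, \cite[Chapter 2]{HS}. Let $J\subset G_b(F)$ be the image of $G_{1,b_1}(F)$ under a morphism. An irreducible representation $\pi$ of $G_b(F)$ restricts to a finite direct sum of irreducible representations of $J$, and their classes are permuted transitively. The algebra $\End_J(\pi)$ is the direct sum of the spaces $\Hom_{G_b(F)}(\pi\otimes\chi,\pi)$ over the characters $\chi$ of $G_b(F)/J$. Every irreducible representation of $J$ occurs in some $\pi$, which is unique up to these twists. Supercuspidality is preserved in both directions.

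\section{Extensions attached to a representation and to its parameter}\label{sec:ext}

In this section we let cocycles and pinned automorphisms act on both sides of the correspondence. We fix a finite Galois extension $K/F$ that splits all the groups considered, and write $\cW$ for the relative Weil group $W_{K/F}$.

\subsection{Duality for tori}

For a torus $T$, let $C_1(T)$ be the abelian group generated by symbols $[w,\lambda]$, where $w\in\cW$ and $\lambda\in X_*(T)$, additive in $\lambda$ and subject to $[ww',\lambda]=[w,\lambda]+[w',w^{-1}\lambda]$. Put $\partial[w,\lambda]=w^{-1}\lambda-\lambda$, so that $\ker\partial=H_1(\cW,X_*(T))$. Every continuous cocycle $\zeta\in Z^1(W_F,\wh T)$ factors through $\cW$, and pairs with $C_1(T)$ by $\langle[w,\lambda],\zeta\rangle=\lambda(\zeta(w))$. For the coboundary $\partial t(w)=t/w(t)$ we have
\begin{equation}\label{eq:cob}
\langle c,\partial t\rangle=(\partial c)(t)^{-1}.
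\end{equation}
Langlands' isomorphism $H_1(\cW,X_*(T))\to T(F)$ sends $[a,\lambda]$ to $N_{K/F}\lambda(a)$ for $a\in K^\times$, and identifies $\langle\,\cdot\,,\zeta\rangle$ with the character of parameter $\zeta$ \cite{Lan97}.

\begin{lemma}\label{lem:tori}
There are homomorphisms $\beta\colon X_*(T)\to T(\breve F)$ and $\theta\colon C_1(T)\to T(\breve F)$, functorial in $T$, such that $\theta(c)\Fr(\theta(c))^{-1}=\beta(\partial c)$, $\kappa(\beta(\lambda))$ is the class of $\lambda$, and $\theta$ restricts to Langlands' isomorphism.
\end{lemma}

\begin{proof}
Let $R=\Res_{K/F}\mathbb G_m$ and choose $\beta_0\in R(\breve F)$ with $\kappa(\beta_0)=1$. The isocrystal $(\breve F\otimes_FK,\beta_0\Fr)$ is simple of slope $1/[K:F]$, so its endomorphism algebra has invariant $-1/[K:F]$. The normalizer of $K^\times$ in this algebra consists of the maps $s\circ\sigma$, where $s\in R(\breve F)$, $\sigma\in\Gal(K/F)$ and $s\,\sigma(\beta_0)=\beta_0\Fr(s)$. Its class as an extension is the inverse of the fundamental class. Hence there is an isomorphism $w\mapsto s_w\circ\bar w$ from $\cW$ to this normalizer with $s_a=a^{-1}$ for $a\in K^\times$.

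Each $\lambda$ gives a homomorphism $\lambda_*=N_{K/F}\circ\lambda\colon R\to T$, and $\lambda_*\circ\sigma=(\sigma^{-1}\lambda)_*$. Put $\beta(\lambda)=\lambda_*(\beta_0)$ and $\theta([w,\lambda])=\lambda_*(s_w)^{-1}$. The relation $s_{ww'}=s_w\bar w(s_{w'})$ shows that $\theta$ is well defined. The equation satisfied by $s_w$ gives the first claim, and the functoriality of $\kappa$ gives the second. Finally, $\theta$ agrees with Langlands' map on the cycles $[a,\lambda]$. These generate $H_1$ when $T$ is a power of $R$, and every $T$ embeds in such a power.
\end{proof}

\subsection{The two extensions}

We define a groupoid $\cB(G)$. Its objects are the triples $\bb=(b,\lambda,d)$, where $b$ is basic, $\lambda\in X_*(G_{\ab})$, $d\in G_{\ab}(\breve F)$, and $d\beta(\lambda)\Fr(d)^{-1}$ is the image of $b$ in $G_{\ab}$. A morphism $\bb\to\bb'$ is an element $g\in G(\breve F)$ with $b'=gb\Fr(g)^{-1}$. By Lemma \ref{lem:tori}, every basic $b$ underlies an object, and each morphism determines a unique $c(g)\in C_1(G_{\ab})$ with
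\[
\partial c(g)=\lambda'-\lambda,\qquad\theta(c(g))=d'^{-1}g_{\ab}\,d.
\]
Let $\cP(G)$ be the groupoid of $L$-parameters, with morphisms given by $\wh G$-conjugation. We regard $(b,\pi)$ and $(\varphi,\rho)$ as functors $\pi$ and $\rho$ from these groupoids to vector spaces, each supported on one isomorphism class.

Let a finite group $A$ act on $G$ by pinned automorphisms, and put
\[
\cZ(G)=Z^1(W_F,\wh G_{\ab}),\qquad\cG(G)=\cZ(G)\rtimes A.
\]
This group acts strictly on functors $\cF$ on either groupoid. The group $A$ acts by transport of structure. For $\zeta\in\cZ(G)$, on $\cB(G)$ we put $(\zeta\cF)(\bb)=\cF(\bb)$ and $(\zeta\cF)(g)=\langle c(g),\zeta\rangle\cF(g)$. On $\cP(G)$ we put $(\zeta\cF)(\varphi)=\cF(\zeta^{-1}\varphi)$. On isomorphism classes, these are the usual twists.

Let $x=(b,\pi)\in\Irr_{\cusp}(G)$ have stabilizer $\cG(G)_x$. The pairs $(\gamma,u)$, where $u\colon\gamma\pi\to\pi$ is an isomorphism, form a group $E_\pi$ under $(\gamma,u)(\gamma',u')=(\gamma\gamma',u\circ\gamma(u'))$. It is a central extension of $\cG(G)_x$ by $\C^\times$. We usually write $u$ for $(\gamma,u)$. By Assumption \ref{A1}(2),(3), the parameter of $x$ has the same stabilizer, and it defines a second extension $E_\rho$ in the same way. Evaluating at $\varphi$ gives
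\begin{equation}\label{eq:mackey}
E_\rho=\bigl\{(n,U)\bigm| n\in\wh G\rtimes A,\ {}^n\varphi\in\cZ(G)\varphi,\ U\rho(s)U^{-1}=\rho(nsn^{-1})\bigr\}\big/\{(s,\rho(s))\},
\end{equation}
where $s$ runs over $S_\varphi$, and $(n,U)$ lies over $(\zeta,a)$ if $n\in\wh G\rtimes a$ and ${}^n\varphi=\zeta^{-1}\varphi$. This is the usual obstruction to extending $\rho$. In the same way, $E_\pi|_{A_x}$ is the obstruction to extending $\pi$ to its stabilizer in
\[
(G\rtimes A)_b(F)=\{g\rtimes a\mid g\,a(b)\Fr(g)^{-1}=b\}.
\]

Each $t\in\wh G_{\ab}$ gives a natural isomorphism $e_t\colon(\partial t)\cF\to\cF$. At $(b,\lambda,d)$ it is the scalar $\lambda(t)$, which is natural by \eqref{eq:cob}. At $\varphi$ it is $\cF(t)$. In \eqref{eq:mackey} it corresponds to $(t^{-1},1)$. On both sides $t\mapsto e_t$ is a homomorphism, and conjugation by an element over $(\zeta,a)$ takes $e_t$ to $e_{a(t)}$. If $\partial t=1$, then $e_t$ is the scalar $\kappa(b)(t)$ on both sides, by Assumption \ref{A1}(1). Hence $e_t\mapsto e_t$ defines an isomorphism $q_0$ between the restrictions of $E_\pi$ and $E_\rho$ to the group of coboundaries.

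\subsection{Multiplicity spaces}\label{ss:mult}

An $A$-equivariant morphism $f\colon G_1\to G$ induces functors $\cB(G_1)\to\cB(G)$ and $\cP(G)\to\cP(G_1)$, and a homomorphism $\cG(G)\to\cG(G_1)$, written $\gamma\mapsto\gamma_1$. For $x_1\in\Irr_{\cusp}(G_1)$ and $x\in\Irr_{\cusp}(G)$, put
\[
V_f(x_1,x)=\Hom(\pi_1,f^*\pi),\qquad\wh V_f(x_1,x)=\Hom(\wh f^*\rho_1,\rho).
\]
They have the same dimension by Assumption \ref{A1}(3). If it is nonzero, we say that $x_1$ \emph{lies under} $x$.

Suppose that $\gamma$ fixes $x$ and $\gamma_1$ fixes $x_1$. A pair of lifts $(u,u_1)$ acts on $V_f$, or on $\wh V_f$, by $v\mapsto u\circ\gamma(v)\circ u_1^{-1}$. The following properties hold on both sides and are immediate from the definitions.
\begin{itemize}
\item[(M1)] The pair $(e_t,e_{\wh f(t)})$ acts trivially.
\item[(M2)] For $g\colon G_2\to G_1$, composition $V_f(x_1,x)\otimes V_g(x_2,x_1)\to V_{fg}(x_2,x)$ is equivariant, and it kills no nonzero pure tensor.
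\end{itemize}
If $\dim V_f=1$, each $u$ has a unique partner $u_1$ such that $(u,u_1)$ acts trivially. This identifies the pullbacks of $E_\pi$ and $E_{\pi_1}$ to the group of such $\gamma$, and likewise those of $E_\rho$ and $E_{\rho_1}$. We call these identifications \emph{transfer} along $f$. Transfer respects the elements $e_t$ by (M1), and it is transitive by (M2).

\section{Comparison of extensions}\label{sec:comp}

In this section we work under Assumption \ref{A1} and prove the following theorem.

\begin{condition}\label{C}
For every $F$-simple factor of $G_{\ad}$, its stabilizer in $A$ acts on it through a group all of whose Sylow subgroups are cyclic.
\end{condition}

\begin{theorem}\label{thm:comparison}
Suppose that Condition \ref{C} holds and that $K$ is sufficiently large in terms of $G$. Then for every $x\in\Irr_{\cusp}(G)$ there is an isomorphism $E_\pi\simeq E_\rho$ of central extensions of $\cG(G)_x$ that sends $e_t$ to $e_t$ for all $t$.
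\end{theorem}

\subsection{Auxiliary tori}

\begin{lemma}\label{lem:cover}
Let $T$ be a torus and let $N_{K/F}T(K)\subset B\subset T(F)$ be a subgroup. There is a homomorphism $T'\to T$ of tori split by $K$, surjective on cocharacters, such that $T'(F)$ has image $B$.
\end{lemma}

\begin{proof}
Let $\Lambda=\Z[\Gal(K/F)]$. Represent an element $v\in B$ by a cycle $\sum_{i=1}^n[w_i,\lambda_i]$. Adding terms with $\lambda_i=0$, we may assume that the $\bar w_i$ exhaust $\Gal(K/F)$. Let $\epsilon_i$ be the basis of $\Lambda^n$, and put
\[
\xi=\sum_i(\bar w_i^{-1}-1)\epsilon_i,\qquad L_v=\Lambda^n/\Lambda\xi.
\]
If $a\in\Lambda\otimes\mathbb Q$ and $a\xi\in\Lambda^n$, then all coefficients of $a$ are congruent modulo $\Z$. Since the norm element kills $\xi$, it follows that $a\xi\in\Lambda\xi$. Thus $L_v$ is a lattice, and $\epsilon_i\mapsto\lambda_i$ defines a map $L_v\to X_*(T)$. In the exact sequence
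\[
H_1(\cW,\Lambda^n)\to H_1(\cW,L_v)\to(\Lambda\xi)_{\cW},
\]
the cycle $\sum[w_i,\epsilon_i]$ maps to the generator $\xi$. So the image of $H_1(\cW,L_v)$ in $T(F)$ is generated by $v$ and by certain norms from $K$. The group $B/N_{K/F}T(K)$ is finite. We take for $T'$ the product of $\Res_{K/F}T_K$ with the tori of cocharacter lattice $L_v$, where $v$ runs over representatives of this group.
\end{proof}

\subsection{Character twists}\label{ss:twists}

Suppose in this subsection that $G_{\der}$ is simply connected, so that $G_b(F)\to G_{\ab}(F)$ is surjective. Let $Y_x$ be the group of characters of $G_{\ab}(F)$ that fix $x$. They are trivial on the image of $Z(G)^\circ(F)$, which has finite index. We take $K$ so large that this image contains $N_{K/F}G_{\ab}(K)$. This requirement is stable under products of groups.

Let $E^0_\pi$ and $E^0_\rho$ be the parts of the two extensions that lie over $\cZ(G)$. They map onto $Y_x$, with central kernel generated by $\C^\times$ and the $e_t$. Call a subgroup $Y\subset Y_x$ \emph{isotropic} if its preimage in $E^0_\pi$ is abelian. Cyclic subgroups are isotropic. A \emph{$Y$-cover} is a morphism
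\[
p\colon G'=G\times_{G_{\ab}}T'\longrightarrow G,
\]
where $T'\to G_{\ab}$ is as in Lemma \ref{lem:cover} and $T'(F)$ has image $\bigcap_{\chi\in Y}\ker\chi$. The kernel of $p$ is a torus, so $p$ is surjective on $\breve F$-points and $b$ lifts to $G'$.

Let $Y$ be isotropic, let $p$ be a $Y$-cover, and let $x'$ lie under $x$. Clifford theory gives $\dim V_p(x',x)=1$. A cocycle whose character lies in $Y$ becomes a coboundary for $G'$. We can therefore transfer to $x'$, apply $q_0$, and transfer back. This gives an isomorphism $q_{p,x'}$ between the preimages of $Y$ in $E^0_\pi$ and $E^0_\rho$.

\begin{lemma}\label{lem:q}
The maps $q_{p,x'}$ are the restrictions of a single $\C^\times$-equivariant bijection $q\colon E^0_\pi\to E^0_\rho$ over $\cZ(G)$. It extends $q_0$. It commutes with conjugation by $\cG(G)$ and with isomorphisms of pinned groups. For a product of groups, $q(u\otimes u')=q(u)\otimes q(u')$.
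\end{lemma}

\begin{proof}
Let $Y'\subset Y''$ be isotropic, with covers $G'$ and $G''$, and let $x'$ and $x''$ lie under $x$. We may assume that $b'$ and $b''$ map to $b$, so that $\pi'$ and $\pi''$ are subspaces of $\pi$. The group $G_b(F)$ permutes transitively the irreducible subspaces for the common kernel of $Y''$, and $\pi'$ contains one of them. After conjugating $(b'',\pi'')$ by a lift of an element of $G_b(F)$, we may thus assume that $\pi''\subset\pi'$.

The fiber product $G'\times_GG''$ is a $Y''$-cover. The element $(b',b'')$ and the pullback of $\pi''$ define a pair $x'''$ that lies under both $x'$ and $x''$. By (M2), all the multiplicities involved are one. Transfer is transitive and respects $q_0$, so the maps defined by $x'$ and by $x''$ both agree with the one defined by $x'''$. Taking $Y'$ cyclic proves the first assertion.

The construction commutes with isomorphisms. It commutes with a twist $\zeta$ because we may keep the cover and replace $x'$ by $\zeta x'$. For the last assertion, use the product of two covers attached to cyclic groups.
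\end{proof}

So far $q$ is known to be multiplicative only over isotropic subgroups.

\begin{proposition}\label{prop:q}
If $K$ is sufficiently large in terms of $G$, then $q$ is a homomorphism.
\end{proposition}

\begin{proof}
For $u,v\in E^0_\pi$, define $\delta(u,v)\in\C^\times$ by $q(u)q(v)=\delta(u,v)q(uv)$. Since $q$ commutes with conjugation, $q(uvu^{-1})=q(u)q(v)q(u)^{-1}$. Thus the scalar commutators $[u,v]$ and $[q(u),q(v)]$ are equal, and so $\delta(u,v)=\delta(v,u)$.

Now take finitely many pairs $(u_i,v_i)$, for possibly different groups and representations. If $\prod[u_i,v_i]=1$, then $\bigotimes u_i$ and $\bigotimes v_i$ commute, so their characters generate an isotropic subgroup for the product group. Lemma \ref{lem:q} gives
\begin{equation}\label{eq:prod}
\prod_i[u_i,v_i]=1\quad\Longrightarrow\quad\prod_i\delta(u_i,v_i)=1.
\end{equation}
Applying this to $(u,v)$ and $(v,u)$ shows that $\delta(u,v)^2=1$.

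To remove the sign, let $m$ be the index of the image of $Z(G)^\circ(F)$ in $G_{\ab}(F)$, so that $[u,v]^m=1$. Put $n=2m$ and $F'=F(\mu_n)$. The Galois group of $F'$ has a quotient $(\Z/n\Z)^2$, and we consider the Heisenberg projective representation of dimension $n$ of this quotient. By Tate's theorem \cite[\S6]{Ser}, it lifts to an irreducible representation $\varphi_0$ of $W_{F'}$. Two elements of the image of $\varphi_0$ have as commutator a primitive $n$-th root of unity, and each conjugates $\varphi_0$ to a twist.

Let $G_0=\Res_{F'/F}\GL_n$, let $\rho_0$ be the identity character of $S_{\varphi_0}=\C^\times$, and take $K$ large for $G_0$ as well. By Shapiro's lemma and \eqref{eq:mackey}, the group $E^0_{\rho_0}$ contains a commutator of order $n$. By Assumption \ref{A1}(4), the pair $(\varphi_0,\rho_0)$ is the parameter of a representation. For this representation we obtain $u_0,v_0$ with $[u_0,v_0]$ of order $2m$. Choose $k\geq0$ with $[u,v][u_0,v_0]^{2k}=1$. Then \eqref{eq:prod} gives $\delta(u,v)=\delta(u_0,v_0)^{-2k}=1$.
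\end{proof}

From now on, $K$ is large enough for Proposition \ref{prop:q} to apply to the groups under consideration and to their direct factors.

\subsection{Products of simple groups and tori}

\begin{proposition}\label{prop:product}
Let $G=G_1\times\dots\times G_n\times T$, where $T$ is a torus and each $G_{i,\der}$ is simply connected and $F$-simple. Suppose that $A$ preserves $T$ and permutes the $G_i$, and that the stabilizer of $G_i$ acts on it through a group $A_i$ with cyclic Sylow subgroups. Then $q$ extends to an isomorphism $E_\pi\simeq E_\rho$.
\end{proposition}

\begin{proof}
Suppose first that $G=T$. After a twist we may assume that $\pi$ is the trivial character. Then $\varphi$ is trivial, by Assumption \ref{A1}(3) for $T\to1$. The stabilizer of $x$ is the semidirect product of the coboundaries with the stabilizer $A_b$ of the class of $b$. Both extensions split over $A_b$: the functor $\pi$ can be taken constant on its support, and in \eqref{eq:mackey} we can use the pairs $(a,1)$. Since $q=q_0$ commutes with $A_b$, the claim follows.

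Suppose next that $G=G_i$ and $A=A_i$. Let $Q$ be the fiber product of $E_\pi$ and $E_\rho$ over $\cG(G)_x$, divided by the diagonal $\C^\times$. By Proposition \ref{prop:q} and Lemma \ref{lem:q}, the graph of $q$ gives a normal subgroup of $Q$. The quotient is a central extension by $\C^\times$ of a subgroup of $A_i$. It splits, because a finite group with cyclic Sylow subgroups has trivial Schur multiplier. The preimage of a complement is the graph of the required isomorphism.

In general, write $x=x_1\boxtimes\dots\boxtimes x_n\boxtimes x_T$. Consider the groupoid with objects $1,\dots,n$ in which a morphism $i\to j$ is a pair $\gamma=(\zeta,a)$ with $\gamma x_i=x_j$, where $\zeta\in\cZ(G_j)$ and $a\colon G_i\to G_j$ is induced by an element of $A$. The isomorphisms $\gamma\pi_i\to\pi_j$ form a central extension of this groupoid, and so do the isomorphisms $\gamma\rho_i\to\rho_j$.

In each connected component, choose a vertex and identify the two extensions of its automorphism group as in the previous paragraph. Extend this identification to the component by choosing, on each side, lifts of one morphism to every other vertex. Since $q$ commutes with conjugation, the result extends $q$ at every vertex.

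An element of $E_\pi$ or $E_\rho$ is a tensor product of lifts of morphisms $i\to a(i)$ and of an element for $T$, followed by the permutation of the factors. Such elements compose factor by factor. The tensor product of our identifications is therefore an isomorphism $E_\pi\simeq E_\rho$, and it extends $q$ by Lemma \ref{lem:q}.
\end{proof}

\subsection{Passage to a subgroup}

\begin{proposition}\label{prop:descent}
Let $f\colon G_1\to G$ be an injective $A$-equivariant morphism, with $G_{\der}$ simply connected, and let $x_1$ lie under $x$. If $q$ extends to an isomorphism $\iota\colon E_\pi\to E_\rho$, then the conclusion of Theorem \ref{thm:comparison} holds for $x_1$.
\end{proposition}

\begin{proof}
Characters of $G_{1,\ab}(F)$ extend to $G_{\ab}(F)$, and coboundaries lift. So $\cG(G)\to\cG(G_1)$ is surjective, with kernel $Z^1(W_F,\wh{G/G_1})$. By Clifford theory, this kernel acts transitively on the pairs under which $x_1$ lies. Hence the group
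\[
\cG'=\{\gamma\in\cG(G)_x\mid\gamma_1x_1=x_1\}
\]
surjects onto $\cG(G_1)_{x_1}$. Let $E'\subset E^0_\pi$ be the preimage of the kernel of this surjection. It acts on $V=V_f(x_1,x)$ through the pairs $(u,1)$, and on $\wh V=\wh V_f(x_1,x)$ through the pairs $(q(u),1)$. The first action is irreducible, because $E'$ spans $\End_{G_{1,b_1}(F)}(\pi)$.

We claim that $V\simeq\wh V$. The group $E'$ is a central extension of an abelian group by $\C^\times$, and its center has finite index. Its irreducible representations on which $\C^\times$ acts by the identity character therefore all have the same dimension, and are determined by their central characters. Since $\dim V=\dim\wh V$, the space $\wh V$ is irreducible too, and it remains to compare central characters.

Let $u$ be central in $E'$, lying over $\zeta$, and let $Y$ be generated by the character of $\zeta$. This character is trivial on $G_{1,\ab}(F)$. So we can choose a $Y$-cover $p\colon G'\to G$ whose torus has the form $T''\times G_{1,\ab}$, and then $f$ factors as $p\circ g$ through the second factor. The pullback of $\zeta$ to $G'$ is $\partial t$ for some $t=(t'',1)$, and $\wh g(t)=1$. Choose $x'$ under $x$ such that $x_1$ lies under $x'$.

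Scale $u$ so that $(u,e_t)$ acts trivially on $V_p(x',x)$. By the definition of $q$, the pair $(q(u),e_t)$ acts trivially on $\wh V_p(x',x)$. By (M1), the pair $(e_t,1)$ acts trivially on $V_g(x_1,x')$ and on $\wh V_g(x_1,x')$. By (M2), $u$ has a nonzero fixed vector in each of $V$ and $\wh V$. It therefore acts trivially on both, which proves the claim.

Fix an $E'$-isomorphism $\vartheta\colon V\to\wh V$. Let $(u,u_1)\in E_\pi\times E_{\pi_1}$ lie over an element of $\cG'$. Since $\iota$ is a homomorphism extending $q$ and $u$ normalizes $E'$, Schur's lemma gives a unique lift $\wh u_1\in E_{\rho_1}$ with
\[
\vartheta\circ(u,u_1)=(\iota(u),\wh u_1)\circ\vartheta.
\]
The map $(u,u_1)\mapsto\wh u_1$ is a homomorphism, and it is trivial on $E'\times1$. It thus descends to an isomorphism of extensions $E_{\pi_1}\to E_{\rho_1}$. By (M1), it respects the elements $e_t$.
\end{proof}

\subsection{The general case}

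\begin{proof}[Proof of Theorem \ref{thm:comparison}]
We may assume that $A$ fixes the class of $b$. Let $H_i$ be the $F$-simple factors of the simply connected cover of $G_{\der}$. Let $Z_i$ be the torus whose character group is the free abelian group on the set $X^*(Z(H_i))$. It contains $Z(H_i)$, and we put
\[
G_i^\flat=(H_i\times Z_i)/Z(H_i),\qquad G^\flat=\prod_iG_i^\flat,\qquad G'=G\times_{G_{\ad}}G^\flat.
\]
These constructions are canonical, so $A$ acts on $G^\flat$ and $G'$. The projection $p\colon G'\to G$ has kernel $Z^\flat=\prod Z_i$, and $X_*(Z^\flat)$ has a basis permuted by $\Gamma_F\times A$.

In particular $X_*(Z^\flat)_{\Gamma_F}$ is a permutation module for $A$. Being torsion-free, it injects into $\pi_1(G')_{\Gamma_F}$, so the basic classes of $G'$ above that of $b$ form a torsor under it. Since $H^1(A,X_*(Z^\flat)_{\Gamma_F})=0$, one of these classes, say that of $b'$, is fixed by $A$. Since $H^1(F,Z^\flat)=0$, the map $G'_{b'}(F)\to G_b(F)$ is surjective. Thus $x'=(b',\pi\circ p)$ lies under $x$ with multiplicity one, and it is fixed by the image of $\cG(G)_x$. By transfer, it suffices to prove the theorem for $x'$.

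The derived group of $G'$ is $\prod H_i$, so $G'\to G^\flat\times G'_{\ab}$ is injective. By Clifford theory, $x'$ lies under some supercuspidal pair for the target. Condition \ref{C} allows us to apply Proposition \ref{prop:product} to this pair, and Proposition \ref{prop:descent} completes the proof.
\end{proof}

\begin{corollary}\label{cor:disc}
Suppose that $A$ satisfies Condition \ref{C} and fixes the class of $b$. Let $\widetilde S_\varphi$ be the centralizer of $\varphi$ in $\wh G\rtimes A$. There is a bijection between the irreducible representations of $(G\rtimes A)_b(F)$ containing $\pi$ and those of $\widetilde S_\varphi$ containing $\rho$, under which the multiplicity of $\pi$ equals that of $\rho$.
\end{corollary}

\begin{proof}
By Clifford theory, the two sets are parametrized by the irreducible representations of $E_\pi|_{A_x}$ and $E_\rho|_{A_x}$ on which $\C^\times$ acts by the inverse of the identity character. The multiplicities are their dimensions.
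\end{proof}

Supercuspidality has been used only through its stability under products, twists and Clifford theory. If Assumption \ref{A1} is made for all irreducible representations, then Theorem \ref{thm:comparison} and Corollary \ref{cor:disc} hold for all of them, with the same proofs.

\section{The algebra attached to a Bernstein block}\label{sec:block}

This section uses neither assumption. We fix $M\subset G$ and put $\cO=\C[X]$ and $\cK=\C(X)$. For a prime divisor $D\subset X$, let $\cO_D$ be its local ring and $t_D$ a uniformizer.

\subsection{A residue construction}\label{ss:residue}

Let $\Omega$ be a finite group of transformations of $X$ of the form $\gamma\colon y\mapsto z\,w(y)$, with $z\in X_u$ and $w\in W$. We always write $(z,w)$ for the data of $\gamma$. Let $\Omega_D$ be the subgroup that fixes $D$ pointwise. It has order at most two, since the linear part of a nontrivial element of $\Omega_D$ is a real reflection. If $\Omega_D\neq1$, then $D$ is a coset of a subtorus by an element of $X_u$, so $D\cap X_u$ is Zariski dense in $D$.

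Let $E$ be a central extension of $\Omega$ by $\C^\times$, and choose lifts $u_\gamma\in E$. Let $\cA(E)=\bigoplus_\gamma\cK u_\gamma$ be the crossed product, in which $u_\gamma f=\gamma(f)u_\gamma$. Let $r=(r_\alpha)_{\alpha\in\Sigma}$ be a family in $\cK^\times$ with $\gamma(r_\alpha)=r_{w\alpha}$, and put
\[
r_\gamma=\prod_{\alpha>0,\ w^{-1}\alpha<0}r_\alpha.
\]
Let $\cD$ be the set of prime divisors along which some $r_\alpha r_{-\alpha}$ has a pole. A \emph{marking} assigns to each $D\in\cD$ an element $u_D\in E$ of order two, lifting a nontrivial element of $\Omega_D$, such that $u_\gamma u_Du_\gamma^{-1}=u_{\gamma D}$. Given a marking, we define
\[
\cH(E,r)=\bigcap_D\cH_D,\qquad
\cH_D=\begin{cases}
\sum_\gamma\cO_D\,r_\gamma u_\gamma&(D\notin\cD),\\[2pt]
\sum_\gamma\bigl(\cO_D\,u_\gamma+\cO_D\,t_D^{-1}(1-u_D)u_\gamma\bigr)&(D\in\cD).
\end{cases}
\]
When $\Omega$ is a Weyl group, $E$ is split and $r_\alpha=(1-q_F^{-1}\alpha^\vee)/(1-\alpha^\vee)$, these are the residue conditions by which \cite{GKV} describes the Iwahori--Hecke algebra. When $M=G$, we get the twisted crossed product of $\cO$ with $\Omega$.

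\begin{lemma}\label{lem:marking}
The subspaces $\cH(E,r)$ given by two markings are conjugate under $\cK^\times$.
\end{lemma}

\begin{proof}
The markings differ by an $\Omega$-invariant family of signs $\varepsilon_D$. Choose $f\in\cO$ whose divisor is the sum of the $D$ with $\varepsilon_D=-1$. Then $f^{-1}u_\gamma f=(\gamma(f)/f)u_\gamma$, and $\gamma(f)/f\in\cO^\times$. The nontrivial element of $\Omega_D$ acts by $-1$ on $t_D\cO_D/t_D^2\cO_D$, so for this element $\gamma(f)/f\equiv\varepsilon_D$ modulo $t_D$. Conjugation by $f^{-1}$ thus carries each $\cH_D$ for one marking to $\cH_D$ for the other.
\end{proof}

\subsection{Intertwining operators}

Let $\fs=[M_b,\pi]$ be an inertial class of $G_b$, with $\pi$ unitary. Let $\Omega$ be the finite group of transformations $y\mapsto z\,w(y)$ such that $w\pi\simeq\pi\otimes\chi_z$. We embed it in $\cZ(M)\rtimes W$ by $\gamma\mapsto(z^{-1},w)$. It then fixes $(b,\pi)$, and we put $E=E_\pi|_\Omega$.

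For a morphism $g$ in $\cB(M)$, the function $\nu(g)\colon y\mapsto\langle c(g),y\rangle$ is an algebraic character of $X$. Let $\pi_\cO$ be the functor $\pi\otimes\cO$, on which $g$ acts by $\pi(g)\otimes\nu(g)$. We use the same symbol for its value at a fixed object $\bb$ over $b$. Let $\Pi$ be the normalized parabolic induction $i_P(\pi_\cO)$. We recall four standard facts \cite[VI.10]{Ren}, \cite[IV]{Wal}, \cite[\S1]{Hei}, \cite{Sil}.

\begin{itemize}
\item[(I1)] The representation $\Pi$ is a finite sum of copies of Bernstein's progenerator, so $\Rep^{\fs}(G_b(F))\simeq\Mod\End(\Pi)$. It is free over $\cO$, and the Bernstein center is $\cO^\Omega$. Every $\cK$-linear endomorphism of the representation $\Pi\otimes_\cO\cK$ is a scalar.
\item[(I2)] The standard operators $J_{Q|Q'}\colon i_{Q'}(\pi_\cO)\otimes_\cO\cK\to i_Q(\pi_\cO)\otimes_\cO\cK$ commute with transport of structure, up to positive constants. On $X_u$, the adjoint of $J_{Q|Q'}$ is $J_{Q'|Q}$. Up to positive constants, $J_{Q|Q'}J_{Q'|Q''}=(\prod j_\alpha)J_{Q|Q''}$, where $\alpha$ runs over the roots in $Q$ and $Q''$ but not in $Q'$.
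\item[(I3)] If some $j_\alpha$ has a pole along $D$, then $\Omega_D\neq1$. Along every other prime divisor, each $J_{Q|Q'}$ is regular and nonzero.
\item[(I4)] For $y\in X_u$, the commuting algebra of $i_P(\pi\otimes\chi_y)$ is spanned by the normalized operators attached to the stabilizer $\Omega_y$. Its dimension is the index in $\Omega_y$ of the group generated by the reflections in those $\alpha$ for which $j_\alpha$ has a pole at $y$.
\end{itemize}

We call a family $r$ as in Section \ref{ss:residue} \emph{normalizing} if $r_{-\alpha}=\overline{r_\alpha}$ on $X_u$ and $j_\alpha$ is a positive constant times $r_\alpha r_{-\alpha}$. Such families exist. Indeed, $j_\alpha$ is a rational function of the primitive character $z_\alpha$ of $X$ in the direction of $\alpha^\vee$, and it is non-negative for $|z_\alpha|=1$. There it is a positive multiple of $|r_\alpha|^2$, for a unique rational function $r_\alpha$ of $z_\alpha$ with no zero or pole in $|z_\alpha|<1$ and with value $1$ at $0$. Uniqueness gives the remaining properties.

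\begin{theorem}\label{thm:block}
For any normalizing family $r$, there is a marking of $E$ such that $\cH(E,r)$ is a subalgebra of $\cA(E)$ isomorphic to $\End(\Pi)$. The isomorphism is the identity on $\cO$.
\end{theorem}

\begin{proof}
\emph{Step 1: the action of $E$.} An element $u\in E$ over $\gamma$ is a family of isomorphisms $\pi(\bb')\to\pi(w\bb')$ such that $\pi(wg)u=\nu(wg)(z)^{-1}u\,\pi(g)$. We also have $\gamma(\nu(g))=\nu(wg)(z)^{-1}\nu(wg)$. Hence the $\gamma$-semilinear maps $u\otimes\gamma$ satisfy
\[
(u\otimes\gamma)\,\pi_\cO(g)=\pi_\cO(wg)\,(u\otimes\gamma).
\]
Choose a morphism $m\colon w\bb\to\bb$, and let $n_w$ be the Tits lift of $w$. Then $n=mn_w$ lies in $G_b(F)$. The formula
\[
(\ell_uf)(g)=\pi_\cO(m)\,(u\otimes\gamma)\,f(n^{-1}g)
\]
defines a $\gamma$-semilinear isomorphism $i_Q(\pi_\cO)\to i_{wQ}(\pi_\cO)$ for every $Q$. Changing $m$ multiplies it by a positive constant. Computing $\ell_{uu'}$ with the morphism $m\,w(m')$, we find that $\ell_u\ell_{u'}$ is a positive multiple of $\omega_\pi(\tau(w,w'))\ell_{uu'}$. Here $\omega_\pi$ is the central character and $\tau$ is the Tits cocycle \eqref{eq:tits}.

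By (I2) and Lemma \ref{lem:gauge}, the operators $r_\gamma^{-1}J_{P|wP}\ell_u$ on $\Pi\otimes_\cO\cK$ are therefore multiplicative up to the product of $\omega_\pi\circ\tau$ with a cocycle valued in $\mathbb R_{>0}$. The first is a coboundary by Lemma \ref{lem:tits}, and the second because $\Omega$ is finite. After multiplying by constants depending only on $\gamma$, we obtain an action $u\mapsto I_u$ of $E$.

This gives a homomorphism from $\cA(E)$ to the algebra of $\cK^\Omega$-linear endomorphisms of the representation $\Pi\otimes_\cO\cK$. It is injective because $\cA(E)$ is simple. After extending scalars from $\cK^\Omega$ to $\cK$, the representation becomes a sum of $|\Omega|$ copies of $\Pi\otimes_\cO\cK$. By (I1), both algebras thus have dimension $|\Omega|^2$ over $\cK^\Omega$, and the homomorphism is bijective.

Every endomorphism of $\Pi$ commutes with $\cO^\Omega$. So $\End(\Pi)$ is the set of $h\in\cA(E)$ that preserve $\Pi$. Since $\Pi$ is free over $\cO$, this means that $h$ is \emph{regular} along each $D$, in the sense that $h\Pi\subset\Pi_D=\Pi\otimes_\cO\cO_D$. It suffices to show that $\cH_D$ has an $\cO_D$-basis of regular elements whose reductions $\Pi\to\Pi_D/t_D\Pi_D$ are linearly independent over the residue field of $D$.

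\emph{Step 2: the case $\Omega_D=1$.} Here $D\notin\cD$, and the operators $r_\gamma I_{u_\gamma}$ are regular with nonzero reduction, by (I3). For the action of $\cO$ by precomposition, the reductions are eigenvectors with characters $f\mapsto\gamma(f)|_D$. For any $D$, two such characters coincide only when the elements $\gamma$ lie in the same coset $\Omega_D\gamma$. The reductions are therefore independent.

\emph{Step 3: the case $\Omega_D\neq1$.} By (I2), the operator $I_u$ is a fixed multiple of a unitary operator at each point of $X_u$ where it is defined. Its matrix coefficients are thus bounded on $X_u$, and they have no pole along $D$, since $D\cap X_u$ is Zariski dense in $D$. The same holds for $I_u^{-1}$ along $\gamma^{-1}D$, so $I_u$ is an isomorphism $\Pi_{\gamma^{-1}D}\to\Pi_D$. Let $u_0\in E$ be an element of order two over the generator $\gamma_0$ of $\Omega_D$. Applying (I4) at general points of $D\cap X_u$, we see that $I_{u_0}$ is a scalar modulo $t_D$ if and only if $D\in\cD$.

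If $D\notin\cD$, then each $r_\gamma$ is a unit in $\cO_D$, by (I3). The reductions of $I_u$ and $I_{u_0}I_u$ are independent, and different cosets are separated by their characters as in Step 2.

If $D\in\cD$, the scalar is $\pm1$. Let $u_D=\pm u_0$ be the lift with $I_{u_D}\equiv1$ modulo $t_D$. By uniqueness, these lifts form a marking. The operator $\nabla=t_D^{-1}(1-I_{u_D})$ preserves $\Pi_D$, and for $f\in\cO$ we have
\[
\nabla f=\gamma_0(f)\nabla+t_D^{-1}(f-\gamma_0(f)).
\]
The last term is a unit for suitable $f$. So the reductions of $I_u$ and $\nabla I_u$ are independent, and they lie in the generalized eigenspace for $f\mapsto\gamma(f)|_D$. As $\gamma$ runs over representatives of $\Omega_D\backslash\Omega$, these operators form the required basis of $\cH_D$.
\end{proof}

\section{The algebra attached to an enhanced $L$-parameter}\label{sec:spec}

In this section we work under Assumptions \ref{A1} and \ref{A2} and prove Theorem \ref{intro1}.

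\subsection{The groups $G_b$}\label{ss:Gb}

Let $\fs=[M_b,\pi]$ with $\pi$ unitary, and let $(\varphi,\rho)\in\Phi_e(M)$ be the parameter of $(b,\pi)$. Put
\[
N=\{n\in\wh G\mid n\text{ normalizes }{}^LM,\ {}^n\varphi\in X\varphi,\ {}^n\rho\simeq\rho\}.
\]
The quotient $\Omega^\vee=N/S_\varphi$ acts faithfully on $X$, by ${}^n(y\varphi)=(n\cdot y)\varphi$. Let $E^\vee$ be its central extension formed by the pairs $(n,U)$ with $n\in N$, as in \eqref{eq:mackey}. Conjugation by $N$ permutes the spaces $\wh{\mathfrak n}_\alpha$, so the family $r^\vee=(r^\vee_\alpha)$ is equivariant. For any marking, we define
\[
\cH^{\fs^\vee}=\cH(E^\vee,r^\vee).
\]
This definition involves only $\wh G$, ${}^LM$, $\varphi$ and $\rho$. By Lemma \ref{lem:marking}, the choice of marking does not matter.

\begin{theorem}\label{thm:main}
We have $\Omega^\vee=\Omega$ and $E^\vee\simeq E$. Markings of $E^\vee$ exist, $\cH^{\fs^\vee}$ is an algebra, and there is an $\cO^\Omega$-linear equivalence $\Rep^{\fs}(G_b(F))\simeq\Mod\cH^{\fs^\vee}$.
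\end{theorem}

\begin{proof}
The normalizer of ${}^LM$ in $\wh G$ is the union of the cosets $\wh M\wh n_w$ for $w\in W$. The bijection $m\wh n_w\mapsto m\rtimes w$ identifies it with $\wh M\rtimes W$, except that the two multiplications differ by the dual Tits cocycle $\wh\tau$. Since the correspondence for $M$ is injective and equivariant, we get $\Omega^\vee=\Omega$. By \eqref{eq:mackey}, the classes of $E^\vee$ and $E_\rho|_\Omega$ differ by $\rho\circ\wh\tau$, which is a coboundary by Lemma \ref{lem:tits}. By Lemma \ref{lem:weyl}, Theorem \ref{thm:comparison} applies to $M$ with $A=W$. Taking $K$ large, we obtain
\[
E^\vee\simeq E_\rho|_\Omega\simeq E_\pi|_\Omega=E.
\]
Since $\varphi$ is bounded and $\wh{\mathfrak n}_{-\alpha}$ is dual to $\wh{\mathfrak n}_\alpha$, we have $r^\vee_{-\alpha}=\overline{r^\vee_\alpha}$ on $X_u$. So $r^\vee$ is normalizing by Assumption \ref{A2}. The theorem follows from Theorem \ref{thm:block}, Lemma \ref{lem:marking} and (I1).
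\end{proof}

Without Assumption \ref{A2}, the same proof gives $\Rep^{\fs}(G_b(F))\simeq\Mod\cH(E^\vee,r)$ for any normalizing family $r$.

\subsection{Arbitrary reductive groups}

Let $H$ be any connected reductive group over $F$. By \cite[\S5.1]{Kal18}, there is an embedding $H\subset G_b$, where $G$ has connected center, $C=G_b/H$ is an induced torus, and $Z(G)(F)\to C(F)$ is surjective. Then $G_b(F)=Z(G)(F)H(F)$, and similarly for Levi subgroups. Every inertial class of $H$ is thus of the form $\fs=[L,\pi|_{L(F)}]$, where $L=M_b\cap H$ and $\pi$ is a unitary supercuspidal representation of $M_b(F)$. The restriction determines $\pi$ up to characters of $C(F)$, and these act freely, as one sees from the central character.

Let $(\varphi,\rho)$ be the parameter of $(b,\pi)$, and let $\bar\varphi$ be the image of $\varphi$ in ${}^LL={}^LM/\wh C$. The map $H^1(W_F,\wh C)\to H^1(W_F,\wh{Z(G)})$ is injective, so the preimage of $S_{\bar\varphi}$ in $\wh M$ is $S_\varphi\wh C$. Fix an object $\bb=(b,\lambda,d)$ of $\cB(M)$, and let $\lambda_C$ be the restriction of $\lambda$ to $\wh C$. Together, $\rho$ and $\lambda_C$ define a representation $\bar\rho$ of $S_\varphi\wh C$. The pair $(\bar\varphi,\bar\rho)$ serves as the enhanced parameter of $\pi|_{L(F)}$; compare \cite[\S5.2]{Kal18}. We define $E^\vee$ and $\cH^{\fs^\vee}$ as in Section \ref{ss:Gb}, with $X$, $\varphi$, $S_\varphi$, $\rho$ replaced by $\bar X=Z(\wh L)^{\Gamma_F,\circ}$, $\bar\varphi$, $S_\varphi\wh C$, $\bar\rho$.

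\begin{theorem}\label{thm:all}
With these definitions, Theorem \ref{thm:main} holds for $\Rep^{\fs}(H(F))$.
\end{theorem}

\begin{proof}
Let $\widetilde\Omega$ be the stabilizer of $(b,\pi)$ in $(X\cdot Z^1(W_F,\wh C))\rtimes W$. By the remarks above, it surjects onto the group $\Omega$ of transformations of $\bar X$ attached to $\pi|_{L(F)}$, and the kernel is $\{\partial t\mid t\in\wh C\}$. Since $W$ acts trivially on $\wh C$, the elements $\lambda_C(t)^{-1}e_t$, for $t\in\wh C$, form a central subgroup of each of $E_\pi|_{\widetilde\Omega}$ and $E_\rho|_{\widetilde\Omega}$. The quotients $\bar E_\pi$ and $\bar E_\rho$ are extensions of $\Omega$. They are isomorphic, because the isomorphism of Theorem \ref{thm:comparison} respects the $e_t$. In \eqref{eq:mackey}, the element $\lambda_C(t)^{-1}e_t$ is $(t^{-1},\bar\rho(t^{-1}))$. Hence $\bar E_\rho\simeq E^\vee$, again by Lemma \ref{lem:tits}.

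Let $\cB_0$ be the subgroupoid of $\cB(M)$ whose objects have the same image as $\bb$ in $\cB(C)$, and whose morphisms have trivial image in $C$. It is stable under $W$, and the automorphism group of $\bb$ in it is $L(F)$. Since $M_b(F)\to C(F)$ is surjective, two of its objects that are isomorphic in $\cB(M)$ are isomorphic in $\cB_0$. On $\cB_0$, cocycles valued in $\wh C$ act trivially, $e_t$ is the scalar $\lambda_C(t)$ for $t\in\wh C$, and $\nu$ takes values in $X^*(\bar X)$.

We may therefore carry out Step 1 of the proof of Theorem \ref{thm:block} with $\cB_0$, $\bar X$ and $\bar E_\pi$, and the elements $mn_w$ now lie in $H(F)$. The rest of that proof uses only (I1)--(I4), which hold for every reductive group. The functions $j_\alpha$ and $r_\alpha^\vee$ for $H$ pull back to those for $G_b$, so $r^\vee$ is normalizing. We conclude as in Theorem \ref{thm:main}.
\end{proof}

\appendix
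\section{Weyl groups of Levi subgroups}\label{app}

For $w\in W$, the Tits lifts $n_w\in G_{\der}(F)$ and $\wh n_w\in\wh G^{\Gamma_F}$ preserve the pinnings of $M$ and $\wh M$ \cite[9.3.5]{Spr}. They define dual actions of $W$ by pinned automorphisms.

\begin{lemma}\label{lem:weyl}
The action of $W$ on $M$ satisfies Condition \ref{C}.
\end{lemma}

\begin{proof}
Passing to the adjoint group and undoing restriction of scalars, we may assume that $G$ is absolutely simple. An $F$-simple factor of $M_{\ad}$ corresponds to a Galois orbit of connected components of the Dynkin diagram of $M$. Its stabilizer acts through diagram automorphisms that commute with $\Gamma_F$. If the orbit is a single component, or consists of two or three copies of $A_1$, this action is through a subgroup of $S_3$.

Otherwise the orbit consists of two copies of $A_k$ with $k\geq2$, and $G$ has type $A_n$ or $E_6$. The diagram automorphisms that commute with $\Gamma_F$ then form a group of order four. It suffices to show that no $w\in W$ preserves and reverses both components. In type $A_n$, no permutation of the coordinates reverses a string of two or more simple roots. In type $E_6$, the components are $\{\alpha_1,\alpha_3\}$ and $\{\alpha_5,\alpha_6\}$ in Bourbaki's numbering. Such a $w$ would negate the weight $(\alpha_1-\alpha_3+\alpha_5-\alpha_6)/3$, which has order three modulo the root lattice. This is impossible, since the Weyl group acts trivially on weights modulo roots.
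\end{proof}

For $w,w'\in W$, put $\Sigma(w,w')=\{\alpha>0\mid w^{-1}\alpha<0,\ (ww')^{-1}\alpha>0\}$. The next computation goes back to \cite[\S2.1]{LS}.

\begin{lemma}\label{lem:gauge}
For an equivariant family $r$ as in Section \ref{ss:residue}, we have
\[
r_\gamma\,\gamma(r_{\gamma'})\,r_{\gamma\gamma'}^{-1}=\prod_{\alpha\in\Sigma(w,w')}r_\alpha r_{-\alpha}.
\]
\end{lemma}

\begin{proof}
Sort the roots by the signs of $\alpha$, $w^{-1}\alpha$ and $(ww')^{-1}\alpha$. The exponent of $r_\alpha$ on the left is $1$ for the patterns $(+,-,+)$ and $(-,+,-)$, and $0$ otherwise.
\end{proof}

By \cite[Lemma 2.1.A]{LS},
\begin{equation}\label{eq:tits}
\tau(w,w')=n_wn_{w'}n_{ww'}^{-1}=\prod_{\alpha\in\Sigma(w,w')}h_\alpha,\qquad h_\alpha=\prod_aa^\vee(-1),
\end{equation}
where $a$ runs over the absolute roots that restrict to a positive multiple of $\alpha$. This set of roots is stable under $\Gamma_F$ and the Weyl group of $M$, so $h_\alpha\in Z(M)(F)$. Moreover $h_\alpha^2=1$, $h_{-\alpha}=h_\alpha$ and $w(h_\alpha)=h_{w\alpha}$. The same formulas in $\wh G$ describe $\wh\tau$, with elements $\wh h_\alpha\in Z(\wh M)^{\Gamma_F}$.

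\begin{lemma}\label{lem:tits}
The cocycles $\omega_\pi\circ\tau$ and $\rho\circ\wh\tau$ on $\Omega$ are coboundaries.
\end{lemma}

\begin{proof}
Unramified characters are trivial on $h_\alpha$, so the signs $\omega_\pi(h_\alpha)$ are invariant under $\Omega$ and under $\alpha\mapsto-\alpha$. The same is true of the signs $\rho(\wh h_\alpha)$, because $\Omega$ preserves the character by which $Z(\wh M)^{\Gamma_F}$ acts on $\rho$. Apply Lemma \ref{lem:gauge} with $r_\alpha=1$ where the sign is $1$, and $r_\alpha=\sqrt{-1}$ where it is $-1$.
\end{proof}

\end{document}
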